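\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{note}[theorem]{Note}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\g}{\mathfrak g}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\NS}{\operatorname{NS}}

\title[Foliations on compact K\"ahler manifolds]{Codimension One Foliations on Compact K\"ahler Manifolds Are Algebraic or Virtually Additive}
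\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article contains two results.
\begin{enumerate}
\item A singular holomorphic foliation of codimension one on a compact K\"ahler manifold either comes from the algebraic reduction, or is given by a closed meromorphic $1$-form on a cyclic cover.
\item A simple compact K\"ahler manifold whose tangent sheaf has a subsheaf of intermediate rank is covered by a torus.
\end{enumerate}
Nothing is assumed about the dimension, the canonical bundle, or the existence of meromorphic vector fields. The classification of codimension one foliations on compact K\"ahler manifolds is thereby reduced to the projective case. The recent K\"ahler minimal model and abundance theorems are used, and only for simple manifolds.
\end{abstract}
\maketitle

\section{Introduction}

The global theory of codimension one holomorphic foliations has been developed mostly on projective manifolds. On a compact K\"ahler manifold $X$ there are two evident sources of such foliations. We call $\cF$ \emph{algebraic} if it is the pull-back of a foliation on a projective manifold by a dominant meromorphic map. We call $\cF$ \emph{virtually additive} (or virtually transversely Euclidean) if its pull-back to some generically finite cover of $X$ is defined by a closed meromorphic $1$-form. The second class is the exceptional one in the study of symmetries of foliations by Lo Bianco, Pereira, Rousseau and Touzet \cite{LRT,LPRT}.

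On a complex torus there are no other examples, by Ghys \cite{Gh} in the nonsingular case and Brunella \cite{Br} in general. Cerveau, Lins Neto, Loray, Pereira and Touzet \cite{CLLPT} treated compact complex manifolds with enough meromorphic vector fields. They showed that a codimension one foliation on such a manifold is algebraic or transversely projective. The expected statement for K\"ahler manifolds, whose formulation we do not claim, drops their hypothesis and has the conclusion known for tori.

\begin{conjecture}\label{conj}
Every singular holomorphic foliation of codimension one on a compact K\"ahler manifold is algebraic or virtually additive.
\end{conjecture}

A special case concerns \emph{simple} manifolds, those in which a very general point is not contained in any proper subvariety of positive dimension. The structure of these manifolds is the subject of a conjecture of Campana, Demailly and Verbitsky \cite{CDV}; see \cite{Ca26,Vi} for fourfolds with few subvarieties.

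\subsection{Main Results}
We prove Conjecture \ref{conj} in every dimension.

\begin{theorem}\label{thm:main}
Let $\cF$ be a singular holomorphic foliation of codimension one on a connected compact K\"ahler manifold $X$. If $\cF$ is not algebraic, then it is defined by a closed meromorphic $1$-form on a generically finite Galois cover of $X$ with cyclic group.
\end{theorem}

For simple manifolds we need neither integrability nor codimension one.

\begin{theorem}\label{thm:simple}
Let $X$ be a simple compact K\"ahler manifold of dimension $n$. If $T_X$ has a coherent subsheaf of rank $p$ with $0<p<n$, then some generically finite cover of $X$ is a complex torus.
\end{theorem}

\begin{note}
Both theorems rely on recent preprints: those of Ou and Cao--P\u aun on pseudo-effectivity, those of Hacon with P\u aun, Xie and Wang on the K\"ahler minimal model program, and those of OpenAI on abundance. We state what we take from them in Section \ref{sec:inputs}. They enter only in the proof of Lemma \ref{lem:simple}.
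\end{note}

Neither hypothesis of Theorem \ref{thm:main} can be dropped.

\begin{example}
An Inoue surface of type $S_M$ carries a foliation by curves and has algebraic dimension zero. It contains no curves, so each of its generically finite covers is bimeromorphic to an \'etale one. Such a cover has no curves and has $b_1=1$, hence no nonzero meromorphic $1$-form. So the theorem fails for non-K\"ahler manifolds.
\end{example}

\begin{example}
Let $S$ be a K3 surface without curves. The fibres of a projection $S\times S\to S$ form a foliation of codimension two. The manifold $S\times S$ is simply connected and has no divisors, so it has no nontrivial cover, no nonconstant meromorphic function and no nonzero meromorphic $1$-form. So the alternative fails in codimension two.
\end{example}

The proof rests on three lemmas. Their terminology is explained in Sections \ref{sec:notation} and \ref{sec:flat}.

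\begin{lemma}\label{lem:simple}
A simple compact K\"ahler manifold of dimension $n\geq2$ has a normal cover $Y$ without divisors, of one of the following two kinds.
\begin{enumerate}
\item $Y$ is a torus.
\item $\Omega^1_Y$ has no coherent subsheaf of rank $p$ with $0<p<n$, and every complex linear representation of $\pi_1(Y_\reg)$ has finite image.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:flat}
Let $E$ be a flat meromorphic $\sltwo$-bundle on a compact K\"ahler manifold $X$. After replacing $X$ by a domination, one of the following holds.
\begin{enumerate}
\item $E$ has a nonzero horizontal meromorphic section.
\item $E$ is the pull-back of a flat meromorphic bundle on a Moishezon variety.
\end{enumerate}
\end{lemma}

Irregular singularities are allowed in Lemma \ref{lem:flat}. Related factorization theorems are known for connections without poles \cite{CCE} and on projective manifolds \cite{LPT}. The third lemma is due to Cerveau, Lins Neto, Loray, Pereira and Touzet \cite{CLLPT}. We include a proof of the version we use.

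\begin{lemma}\label{lem:GV}
Suppose that some meromorphic vector field on $X$ is not tangent to the codimension one foliation $\cF$. Then $\cF$ is algebraic, or there are meromorphic $1$-forms $\omega_0,\omega_1,\omega_2$ on $X$ such that $\omega_0$ defines $\cF$ and $dz+\omega_0+z\omega_1+z^2\omega_2$ is integrable on $X\times\C$.
\end{lemma}

We record two consequences of Theorem \ref{thm:main}. The first is a projectivity criterion.

\begin{corollary}\label{cor:proj}
Let $\cF$ be a codimension one foliation on a compact K\"ahler manifold $X$ which is not virtually additive. Then $a(X)\geq2$. If no subvariety of positive dimension through a very general point is tangent to $\cF$, then $X$ is projective.
\end{corollary}

The second concerns the conjecture, attributed to Brunella and Lins Neto, that a codimension one foliation is transversely projective or pulled back from a projective surface.

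\begin{corollary}\label{cor:BLN}
If that conjecture holds on projective manifolds, it holds on all compact K\"ahler manifolds.
\end{corollary}

\subsection{Idea of the proof}
The conclusion of Conjecture \ref{conj} descends along every dominant map, even one with fibres of positive dimension. We may therefore replace $X$ by a larger variety, built from cycle spaces, on which objects that exist only along the members of a family become global.

Cover $X$ by subvarieties of the least possible positive dimension. They are simple. If they are tangent to $\cF$, then $\cF$ descends to a variety of smaller dimension. Otherwise they inherit a foliation, so by Theorem \ref{thm:simple} they are curves or are covered by tori. Each of them then has a multivalued vector field transverse to $\cF$, and these fields combine into one on a domination of $X$. Unless $\cF$ is algebraic, the argument continues as follows:
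\[
\text{transverse field}\ \xrightarrow{\text{Lemma \ref{lem:GV}}}\ \text{flat $\sltwo$-bundle}\ \xrightarrow{\text{Lemma \ref{lem:flat}}}\ \text{horizontal section}\ \longrightarrow\ \text{closed form}.
\]

Lemma \ref{lem:flat} is proved with the same kind of family, by counting the horizontal sections on a member. If there are three, the bundle descends. If there is one, Hodge theory makes it global. If there is none, the members are curves, and the bundle is pulled back from a space of curves with connection.

For Lemma \ref{lem:simple} we contract all divisors and reach a torus or a symplectic variety. On the latter we show that a pseudo-effective line bundle is nef, and then that it is torsion. Vikash \cite{Vi} takes these two steps, with other tools, for the canonical bundle of a fourfold without divisors and surfaces.

\subsection{Notation and conventions}\label{sec:notation}
\begin{description}
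\item[Variety] An irreducible reduced compact complex space bimeromorphic to a K\"ahler manifold. We pass to smooth K\"ahler models and resolve meromorphic maps without comment.
\item[Domination of $X$] A variety with a dominant meromorphic map to $X$.
\item[Cover] A generically finite domination.
\item[Fibration] A dominant meromorphic map with irreducible general fibre.
\item[Very general] Outside a countable union of proper closed analytic subsets.
\item[Simple] As defined above. Curves count as simple.
\item[$\C(X)$, $a(X)$] The field of meromorphic functions and its transcendence degree.
\item[$U_t$] The fibre over $t$ of a map $U\to T$.
\end{description}

\section{Preliminaries}

\subsection{Families of subvarieties}
The cycle space of a variety has countably many irreducible components, and each of them is a variety \cite{Fu78,Fu82}. The following three lemmas are standard consequences. The third is a form of Campana's quotient construction \cite{Ca81}.

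\begin{lemma}\label{lem:spread}
Let $P\to T$ be a surjective holomorphic map of varieties. Suppose that an irreducible subvariety $Z_t\subset P_t$ is given for very general $t$. Then there are a domination $\widetilde T\to T$ and an analytic family of cycles in the fibres of $P\times_T\widetilde T\to\widetilde T$ which agrees with the given subvarieties over a Zariski dense subset of $\widetilde T$.
\end{lemma}

\begin{proof}
Some component $\mathcal C$ of the cycle space of $P$ contains $[Z_t]$ for a Zariski dense set of $t$. Let $\widetilde T$ be a component, dominating $T$, of the Zariski closure of the corresponding points $(t,[Z_t])\in T\times\mathcal C$.
\end{proof}

The general member of this family has every constructible property common to the $Z_t$.

\begin{lemma}\label{lem:minimal}
Let $\dim X>0$. After replacing $X$ by a cover, there are fibrations $e:U\to X$ and $f:U\to T$ such that the very general fibre of $f$ is simple of positive dimension and $e$ is generically finite on it.
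\end{lemma}

\begin{proof}
Let $d>0$ be least such that the subvarieties of dimension $d$ are not all contained in a countable union of proper analytic subsets. Some compact irreducible family $U\to T$ of such subvarieties sweeps out $X$. The subvarieties of smaller positive dimension lie in a countable union of proper analytic subsets, none of which contains a very general member. That member is therefore simple. Finally, replace $X$ by the Stein factorization of $U\to X$.
\end{proof}

Let $e:U\to X$ and $f:U\to T$ be any two fibrations. Their general fibres are irreducible, so the fibre product
\[
U\times_TU\times_XU\times_T\cdots\times_TU\qquad(2k\text{ factors})
\]
has a unique component $C_k$ dominating every factor. Let $s_0,s_1:C_k\to X$ be induced by $e$ on the first and last factors. Both are fibrations.

\begin{lemma}\label{lem:chains}
For large $k$ there is a fibration $q:X\dashrightarrow Q$ whose fibre through a general point $x$ is $s_1(s_0^{-1}(x))$. The map $q\circ e$ factors through $f$.
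\end{lemma}

\begin{proof}
For general $x$, the set $R_k(x)=s_1(s_0^{-1}(x))$ is an irreducible subvariety containing $x$. Moreover $R_{k+l}(x)$ is the closure of the union of the $R_l(y)$ for general $y\in R_k(x)$. So the $R_k(x)$ increase, and stabilize at some $R(x)$. For general $y\in R(x)$ we have $R(y)\subset R(x)$, with equality by dimension. Thus $x\mapsto[R(x)]$ is a meromorphic map to the cycle space with general fibre $R(x)$. It contracts $e(U_{f(u)})$ for general $u$, since this set lies in $R_1(e(u))$.
\end{proof}

\subsection{Foliations}
A foliation is a saturated subsheaf of $T_X$ stable under the Lie bracket. One that is tangent to the fibres of a fibration is a pull-back from the base. Hence $\cF$ is algebraic if and only if it is tangent to the general fibres of some meromorphic map to a Moishezon variety.

\begin{lemma}\label{lem:descend}
In the situation of Lemma \ref{lem:chains}, let $\cF$ be a foliation on $X$ such that $e^*\cF$ is tangent to the fibres of $f$. Then $\cF$ is a pull-back by $q$.
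\end{lemma}

\begin{proof}
The foliation $e^*\cF$ comes from $T$. So $s_0^*\cF=s_1^*\cF$ on $C_1$, and then on every $C_k$. Thus $s_1^*\cF$ is tangent to the fibres of $s_0$, and $\cF$ is tangent to the fibres of $q$.
\end{proof}

\begin{lemma}\label{lem:domination}
Let $e:U\to X$ be a domination and $\cF$ a codimension one foliation on $X$. If $e^*\cF$ is algebraic, so is $\cF$. If $e^*\cF$ is virtually additive, so is $\cF$.
\end{lemma}

\begin{proof}
A foliation is algebraic exactly when its conormal sheaf lies generically in the span of the differentials of meromorphic functions. If $e$ is a cover, then $\C(U)$ is algebraic over $\C(X)$, so this condition is the same on $U$ and on $X$. By Stein factorization it remains to treat a fibration $e$. Apply Lemma \ref{lem:descend} with $f$ the algebraic reduction of $U$. Then $\cF$ comes from $Q$, which is dominated by $T$ and hence Moishezon.

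For the second assertion we may assume that a closed form $\omega$ defines $e^*\cF$. Being closed and zero on the fibres of $e$, it descends to the Stein factorization of $e$. That is a cover of $X$.
\end{proof}

\subsection{Flat meromorphic bundles}\label{sec:flat}
A \emph{flat meromorphic bundle} on $X$ consists of a vector bundle $E$ on a smooth model, a divisor $D$, and a flat connection $\nabla$ on $E(*D)$. It is \emph{trivial} if it has a frame of horizontal meromorphic sections. It is an \emph{$\sltwo$-bundle} if it has a horizontal meromorphic Lie bracket making the fibres outside $D$ isomorphic to $\sltwo(\C)$. The monodromy then lies in $\operatorname{Aut}(\sltwo)=\PGL_2(\C)$. A section over a dense Zariski open set is meromorphic as soon as its pull-back to a domination is, by the proper mapping theorem applied to its graph.

\begin{lemma}\label{lem:sections}
Let $f:U\to T$ be a fibration and $E$ a flat meromorphic bundle on $U$. There are a flat meromorphic bundle $K$ on $T$ and a horizontal meromorphic injection $f^*K\to E$ such that, for very general $t$, the fibre $K_t$ is the space of horizontal meromorphic sections of $E|_{U_t}$.
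\end{lemma}

\begin{proof}
Let $c$ bound the pole order of $\nabla$. The relative connection is $\cO_T$-linear, so
\[
K_m=\ker\bigl(f_*E(mD)\to f_*(E((m+c)D)\otimes\Omega^1_{U/T})\bigr)
\]
is coherent. For very general $t$, base change holds for all $m$. A horizontal section on $U_t$ has poles only along $D$ and is determined by one value. Hence the ranks of the $K_m$ stabilize, and for large $m$ the sheaf $K=K_m$ has the stated fibres. If $s$ is a local section of $K$, then $\nabla s$ is a meromorphic section of $f^*\Omega^1_T\otimes E$. By flatness its coefficients are horizontal along the fibres, so they are meromorphic sections of $K$. This defines the connection on $K$.
\end{proof}

\begin{lemma}\label{lem:group}
Let $\Gamma\subset\PGL_2(\C)$ be torsion-free.
\begin{enumerate}
\item If $\Gamma$ acts on a line of $\sltwo$ by roots of unity, it acts trivially on that line.
\item If $\Gamma$ is virtually abelian, it fixes a nonzero vector of $\sltwo$.
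\end{enumerate}
\end{lemma}

\begin{proof}
An element acts on $\sltwo$ with eigenvalues $\lambda,1,\lambda^{-1}$, and it is diagonalizable if $\lambda\neq1$. This gives (1). For (2), suppose $\Gamma\ne1$ and let $A$ be a normal abelian subgroup of finite index. An element $g\neq1$ of $A$ has infinite order, so its fixed space is a line $\ell$ and its centralizer is $\exp(\ell)$. Thus $\ell$ is the fixed space of $A$. The finite group $\Gamma/A$ acts on it, and (1) applies.
\end{proof}

\subsection{Minimal models and symplectic varieties}\label{sec:inputs}
Here are the results needed for Lemma \ref{lem:simple}. A normal variety is \emph{strongly $\Q$-factorial} if every reflexive sheaf of rank one has an invertible reflexive power.

\begin{theorem}[\cite{Ou,CP}]\label{thm:psef}
If a compact K\"ahler manifold $X$ is not uniruled, then $K_X$ is pseudo-effective, and so is the determinant of every torsion-free quotient of $\Omega^1_X$.
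\end{theorem}

\begin{theorem}\label{thm:mmp}
Let $X$ be a compact K\"ahler manifold and $B$ a simple normal crossing $\Q$-divisor with coefficients in $[0,1)$. Assume that $K_X+B$ is pseudo-effective.
\begin{enumerate}
\item \textup{\cite{HW}} There is a bimeromorphic map, extracting no divisor, to a strongly $\Q$-factorial compact K\"ahler klt pair $(Y,B_Y)$, where $B_Y$ is the transform of $B$ and $K_Y+B_Y$ is nef.
\item \textup{\cite{OA1}} The $\Q$-line bundle $K_Y+B_Y$ is semiample.
\item \textup{\cite[Theorem 1.2]{OA3}} If $a(X)=0$, every nef line bundle on $X$ has zero real Chern class.
\end{enumerate}
\end{theorem}

The logarithmic Iitaka subadditivity assumed in \cite{OA1} is proved in \cite{OA2}. The next statement is part of the cone theorem for generalized klt pairs.

\begin{theorem}[\cite{HP,HX}]\label{thm:cone}
Let $Y$ be a strongly $\Q$-factorial compact K\"ahler variety and $\gamma\in H^{1,1}_{\mathrm{BC}}(Y,\mathbb R)$. Suppose that on a resolution $\mu:Z\to Y$ we have
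\[
\mu^*\gamma=c_1(K_Z)+[B_Z]+\beta,
\]
where $\beta$ is nef, $B_Z$ is a simple normal crossing $\mathbb R$-divisor with coefficients less than $1$, and $\mu_*B_Z\geq0$. If $\gamma$ is not nef, it is negative on some rational curve.
\end{theorem}

A compact K\"ahler klt variety $Y$ is \emph{irreducible symplectic} if $Y_\reg$ has a holomorphic symplectic form $\sigma$ which generates the algebra of holomorphic forms on every connected finite \'etale cover of $Y_\reg$. Holomorphic forms on the regular locus of a klt variety extend to resolutions, and they have functorial pull-backs \cite{KS}.

\begin{theorem}[\cite{BGL}]\label{thm:BB}
A compact K\"ahler klt variety with numerically trivial canonical class has a finite cover, \'etale in codimension one, which is a product of a torus, irreducible symplectic varieties, and varieties with no holomorphic $2$-form on their regular locus.
\end{theorem}

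\begin{theorem}[\cite{BL}]\label{thm:BL}
Let $Y$ be irreducible symplectic of dimension $2m$. Then $H^2(Y,\Q)$ is a pure Hodge structure with a nondegenerate rational quadratic form $q_Y$. The space $H^{1,1}$ is the orthogonal complement of $\sigma$ and $\bar\sigma$, and on it $q_Y(\alpha)$ is a fixed positive multiple of $\int\alpha^2(\sigma\bar\sigma)^{m-1}$. If $q_Y$ is positive on some line bundle, then $Y$ is projective. In all cases $Y$ has a projective locally trivial deformation.
\end{theorem}

\begin{theorem}[{\cite[Section 13]{GGK}}]\label{thm:GGK}
Let $Y$ be a projective klt variety with numerically trivial canonical class. Suppose that every finite cover \'etale in codimension one has irregularity zero. Then every complex linear representation of $\pi_1(Y_\reg)$ has finite image.
\end{theorem}

\section{Proof of Main Theorem}

\subsection{Simple manifolds}
A simple variety of dimension at least two has algebraic dimension zero and is not uniruled, and its covers are simple.

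\begin{lemma}\label{lem:nodiv}
A simple variety $X$ of dimension $n\geq2$ is bimeromorphic to a strongly $\Q$-factorial compact K\"ahler klt variety $Y$ which has no divisors and has torsion canonical sheaf.
\end{lemma}

\begin{proof}
Since $a(X)=0$, a smooth model has only finitely many prime divisors \cite{Kr}. After a log resolution, the sum $D$ of all of them has simple normal crossings. By Theorem \ref{thm:psef} we can apply Theorem \ref{thm:mmp} to $B=\frac12D$. The semiample $\Q$-line bundle $K_Y+B_Y$ is torsion because $a(Y)=0$.

Let $\kappa$ be a K\"ahler class on $Y$ and $\mu:Z\to Y$ a resolution. As $K_Z$ is pseudo-effective,
\[
-B_Y\cdot\kappa^{n-1}=K_Y\cdot\kappa^{n-1}=K_Z\cdot\mu^*\kappa^{n-1}\geq0.
\]
Hence $B_Y=0$. Every prime divisor of $Y$ is a component of $B_Y$, so there is none.
\end{proof}

\begin{lemma}\label{lem:torsion}
Let $Y$ be a strongly $\Q$-factorial irreducible symplectic variety without divisors. Then every pseudo-effective line bundle $N$ on $Y$ is torsion.
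\end{lemma}

\begin{proof}
Let $\dim Y=2m$. Fix a K\"ahler class $\kappa$ and $\varepsilon>0$, and put $\alpha=c_1(N)+\varepsilon\kappa$. This class is big. By Demailly's regularization \cite{Dem} there is a log resolution $\mu:Z\to Y$ with
\[
\mu^*\alpha=\beta+[G],
\]
where $\beta$ is nef and $G$ is an effective $\mathbb R$-divisor. All components of $G$ are exceptional, since $Y$ has no divisors.

\begin{claim}
$N\cdot C=0$ for every curve $C\subset Y$.
\end{claim}

\begin{proof}[Proof of the claim]
Put $\rho=(\sigma\bar\sigma)^{m-1}$, a positive closed form on $Z$. Let $G_i$ be a component of $G$. By functoriality of pull-back, $\sigma|_{G_i}$ comes generically from $\mu(G_i)$, which has dimension at most $2m-2$. Hence $\int_{G_i}\mu^*\alpha\wedge\rho=0$, and
\[
\int_Z(\mu^*\alpha)^2\rho=\int_Z\mu^*\alpha\,\beta\,\rho=\int_Z\beta^2\rho+\int_G\beta\rho\geq0.
\]
Letting $\varepsilon\to0$ gives $q_Y(N)\geq0$. Since $Y$ is not projective, $q_Y$ is negative semidefinite on $\NS(Y)_\Q$ by Theorem \ref{thm:BL}. So $N$ is orthogonal to $\NS(Y)_\Q$. Integration over $C$ is a rational linear form on $H^2(Y)$ which kills $\sigma$ and $\bar\sigma$. It is therefore the pairing with a rational $(1,1)$-class, that is, with an element of $\NS(Y)_\Q$. The claim follows.
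\end{proof}

The sheaf $K_Y$ is trivial. For small $\delta>0$, the identity
\[
\mu^*(\delta\alpha)=c_1(K_Z)+[\delta G-K_{Z/Y}]+\delta\beta
\]
satisfies the hypotheses of Theorem \ref{thm:cone}. By the claim $\alpha$ is positive on all curves, so it is nef. This holds for every $\varepsilon$, so $N$ is nef. Now $a(Z)=0$ and $K_Z$ is effective, so Theorem \ref{thm:mmp}(3) gives $c_1(\mu^*N)=0$ in $H^2(Z,\mathbb R)$. As $Z$ has no holomorphic $1$-forms, $\mu^*N$ is torsion, and so is $N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:simple}]
Apply Theorem \ref{thm:BB} to the model given by Lemma \ref{lem:nodiv}. The resulting cover $Y'$ has no divisors. It is simple, so it has only one factor. It carries a holomorphic $2$-form, since otherwise its resolution would be projective. If it is a torus, we are done.

Assume that $Y'$ is irreducible symplectic, and let $Y$ be its model given by Lemma \ref{lem:nodiv}. Neither variety has divisors, so they are isomorphic outside subsets of codimension at least two. Hence $Y$ is irreducible symplectic too, and Lemma \ref{lem:torsion} applies to it.

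Suppose that $\Omega^1_Y$ has a subsheaf of rank $p$ with $0<p<n$. It determines a saturated subsheaf $\mathcal S\subset\Omega^1_Z$ on a resolution $Z$. By Theorem \ref{thm:psef}, $\det(\Omega^1_Z/\mathcal S)$ has a singular metric with plurisubharmonic weights. A power of the corresponding reflexive sheaf on $Y$ is a line bundle $N$. The weights extend across subsets of codimension two of the normal space $Y$, so $N$ is pseudo-effective, hence torsion. Since $K_Y$ is trivial, $\det\mathcal S$ is torsion on $Y_\reg$. On a finite \'etale cover of $Y_\reg$ we obtain a nonzero decomposable holomorphic $p$-form. It must be a multiple of a power of $\sigma$. But a decomposable $p$-form has a kernel of dimension $n-p>0$, whereas $\iota_v\sigma^j\neq0$ for $v\neq0$ and $1\le j\leq n/2$. This is a contradiction.

It remains to treat representations. Let $\widetilde Y\to Y$ be a finite cover \'etale in codimension one. The exceptional divisors of a resolution of $\widetilde Y$ have independent cohomology classes, so $\widetilde Y_\reg$ has the same first Betti number as the resolution, namely zero. Thus every subgroup of finite index in $\pi_1(Y_\reg)$ has finite abelianization. Locally trivial families are real analytically locally trivial over the base \cite{AV}. So $Y_\reg$ has the same fundamental group as the regular locus of the projective deformation in Theorem \ref{thm:BL}, and Theorem \ref{thm:GGK} applies to that deformation.
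\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
The annihilator of the subsheaf pulls back to every cover. This excludes the second case of Lemma \ref{lem:simple}.
\end{proof}

\begin{corollary}\label{cor:simpleflat}
Let $W$ be simple of dimension at least two. A flat meromorphic $\sltwo$-bundle on $W$ with torsion-free monodromy has a nonzero horizontal meromorphic section.
\end{corollary}

\begin{proof}
Let $W^\circ$ be the complement of the poles and $Y$ the cover in Lemma \ref{lem:simple}. A dense Zariski open set $Y^\circ\subset Y_\reg$ maps holomorphically to $W^\circ$. Its complement has codimension at least two, so $\pi_1(Y^\circ)=\pi_1(Y_\reg)$. The image of this group has finite index in $\pi_1(W^\circ)$, so the monodromy is virtually abelian. Lemma \ref{lem:group}(2) gives a nonzero horizontal section over $W^\circ$. The pulled-back bundle extends to a reflexive sheaf on $Y$, and the section extends by Hartogs' theorem. Hence it is meromorphic.
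\end{proof}

\subsection{Flat $\sltwo$-bundles}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
We argue by induction on $\dim X$, the case of a point being clear. By Selberg's lemma and the Grauert--Remmert extension theorem for finite covers, we may assume that the monodromy is torsion-free. This persists under pull-back and restriction.

Take $e:U\to X$ and $f:U\to T$ from Lemma \ref{lem:minimal}, and write $E$ also for $e^*E$. Let $f^*K\subset E$ be given by Lemma \ref{lem:sections}. Its fibres are Lie subalgebras. The rank of $K$ cannot be $2$. Indeed, the horizontal sections on a fibre would form a Borel subalgebra, spanned by $n,h$ with $[h,n]=2n$. The unique section completing them to an $\sltwo$-triple would be horizontal and meromorphic as well. Three cases remain.

\medskip
\noindent\textbf{Case 1: $K$ has rank $3$.}
Let $q:X\dashrightarrow Q$ be as in Lemma \ref{lem:chains}. Then $\dim Q<\dim X$. Since $e^*E\simeq f^*K$, we have $s_0^*E\simeq s_1^*E$ as flat meromorphic bundles on $C_1$, and hence on $C_k$. So $s_1^*E$ is trivial on a general fibre of $s_0$, which dominates a general fibre $R$ of $q$. The monodromy of $E|_R$ is therefore finite, hence trivial. A horizontal frame on $R$ is then single-valued and has a meromorphic pull-back, so $E|_R$ is trivial. By Lemma \ref{lem:sections}, $E$ is pulled back from $Q$, together with its bracket. Apply the induction hypothesis on $Q$ and pull the resulting domination back to $X$.

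\medskip
\noindent\textbf{Case 2: $K$ has rank $1$.}
We show that $L=f^*K$ has a nonzero horizontal meromorphic section. Let $\chi$ be its monodromy character.

Suppose that the Killing form is nonzero on $L$. Then $\chi^2=1$, so $\chi=1$ by Lemma \ref{lem:group}(1). A horizontal section of Killing norm $1$ is single-valued and has a meromorphic square. So it is meromorphic.

Suppose now that $L$ is isotropic. Then $L^\perp$ is a bundle of Borel subalgebras, and its action on $L$ gives an exact sequence of flat meromorphic bundles
\[
0\longrightarrow f^*K\longrightarrow L^\perp\longrightarrow\cO_U\longrightarrow0.
\]
Choose the models and the polar divisor $D$ so that $D$ has simple normal crossings and contains the preimage of a divisor of $T$ outside which $(U,D)\to T$ is a smooth family of pairs. Let
\[
\mathcal H=R^1f_*\Omega^\bullet_{U/T}(*D)
\]
be the Gauss--Manin connection, with general fibre $H^1(U_t\setminus D,\C)$. It has regular singularities, because proper direct images of regular holonomic $\mathcal D$-modules are regular \cite[Chapter V]{Bj}. The connecting homomorphism gives a horizontal meromorphic section of $K\otimes\mathcal H$. Its value at $t$ is the obstruction to lifting $1$ to a horizontal meromorphic section of $L^\perp|_{U_t}$. This is nonzero, since $K$ has rank $1$. So $K^\vee$ embeds in $\mathcal H$. In particular $K$ has regular singularities.

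\begin{claim}
The values of $\chi$ are roots of unity.
\end{claim}

\begin{proof}[Proof of the claim]
Consider the exact sequence of local systems
\[
0\to H^1(U_t,\C)\to H^1(U_t\setminus D,\C)\to\C^{\{\text{components of }D\cap U_t\}}.
\]
The last term has finite monodromy. So we may assume that $K^\vee$ lies in the first term. That term is a variation of Hodge structure, polarized over $\mathbb R$ by a K\"ahler class of $U$. By Deligne \cite[1.12--1.13]{De}, it is semisimple and its irreducible summands underlie polarized complex variations. Hence its summands of rank one are unitary. It is also defined over $\mathbb Z$. So the values of $\chi$ are algebraic integers, and the conjugates of $K^\vee$ under $\operatorname{Aut}(\C)$ are again summands of rank one. Kronecker's theorem proves the claim.
\end{proof}

By Lemma \ref{lem:group}(1), $\chi=1$. A connection with regular singularities and trivial monodromy is trivial. This gives the required section.

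\medskip
\noindent\textbf{Case 3: $K=0$.}
By Corollary \ref{cor:simpleflat}, the fibres of $f$ are curves. On each very general fibre choose a meromorphic frame of $E$ and an embedding in $\PP^3$. Apply Lemma \ref{lem:spread} to their graphs in the product of $\PP^3$ with the projective completion of $E^{\oplus3}$. After replacing $T$ by a domination, we obtain a meromorphic frame of $E$ on $U$ and a map $y:U\dashrightarrow\PP^3$ which is birational on the general fibre. We still have $K=0$.

Let $x$ be an affine coordinate of $y$ which is nonconstant on the general fibre. Let $M$ be the connection matrix in our frame. Its restriction to the fibres is $a\,dx$, where $a$ is a matrix of meromorphic functions on $U$. Let $\gamma$ be the list of structure constants of the bracket. Then $\varphi=(y,a,\gamma)$ is a meromorphic map from $U$ to a projective variety $V$. It induces a meromorphic map
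\[
c:T\dashrightarrow\operatorname{Chow}(V),\qquad t\longmapsto[\varphi(U_t)].
\]
Let $S$ be a component of a very general fibre of $c$, and $C\subset V$ the corresponding curve. The map $(f,\varphi)$ identifies the family over $S$ bimeromorphically with $S\times C$, and $x,a,\gamma$ become functions on $C$. Write
\[
M=a\,dx+M',
\]
where $M'$ involves only differentials from $S$.

Let $w$ be a local vector field on $S$. Since $w(a)=0$, flatness says that $M'(w)$ is a horizontal meromorphic endomorphism of $E$ on each general curve $\{s\}\times C$. Since $w(\gamma)=0$ and the bracket is horizontal, $M'(w)$ is a derivation of the bracket. The map $\operatorname{ad}$ identifies $E$ horizontally with its bundle of derivations. As $K=0$, we get $M'(w)=0$.

Thus the frame is horizontal along the subvarieties $S\times\{p\}$. These are the components of the very general fibres of $(c\circ f,\varphi)$, a map with projective image. By Lemma \ref{lem:sections}, $E$ is pulled back from the Stein factorization of this map, which is Moishezon.
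\end{proof}

\subsection{Transverse vector fields}

\begin{proof}[Proof of Lemma \ref{lem:GV}]
Let $v$ be the vector field, and let $\omega$ be the meromorphic $1$-form which defines $\cF$ and satisfies $\omega(v)=1$. The pull-back of $\omega$ by the formal flow $(x,z)\mapsto\exp(zv)(x)$ is
\[
dz+A,\qquad A=\sum_{j\geq0}z^j\omega_j,\qquad\omega_j=\tfrac1{j!}\mathcal L_v^j\omega.
\]
Write a prime for $\partial/\partial z$ and $d$ for the differential on $X$. Integrability means
\begin{equation}\label{eq:MC}
dA=A\wedge A'.
\end{equation}

Put $k=\C(X)$, choose a transcendence basis $(x_b)$, and let $\partial_b$ be the corresponding derivations of $k$. If $\omega_0$ is a $k$-linear combination of the $dx_b$, then $\cF$ is algebraic. Otherwise choose, among the $\omega_j$, a maximal family $\eta_1=\omega_0,\eta_2,\dots,\eta_r$ such that the $\eta_i$ and $dx_b$ are independent over $k$. By Cramer's rule they are independent at a general point, so the family is finite. Write
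\[
A=\sum_i\xi_i\eta_i+\sum_b\zeta_b\,dx_b,\qquad\xi_i,\zeta_b\in k[[z]].
\]
Give $k[[z]]$ the bracket of vector fields, $[\xi,\zeta]=\xi\zeta'-\xi'\zeta$, and let $\g$ be the $k$-span of the $\xi_i$. Reduce \eqref{eq:MC} modulo $\g$. The coefficients of $\eta_i\wedge\eta_j$ and $\eta_i\wedge dx_b$ give
\begin{equation}\label{eq:normal}
[\xi_i,\xi_j]\in\g,\qquad\partial_b\xi_i+[\xi_i,\zeta_b]\in\g.
\end{equation}

So $\g$ is a Lie algebra of dimension $r$, and $\xi_1(0)=1$. Bracketing with $\xi_1$ lowers a positive order of vanishing by one, so the orders occurring in $\g$ are $0,\dots,r-1$. Elements of orders $r-2$ and $r-1$ have a bracket of order $2r-4$, whence $r\leq3$. After a formal change of the coordinate $z$ over $k$ which fixes $0$, the algebra $\g$ is spanned by $1,\dots,z^{r-1}$. This is Lie's classification: straighten $\xi_1$ if $r=1$, straighten a generator of $[\g,\g]$ if $r=2$, and linearize an element of order one if $r=3$.

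A change $z=\phi(\tilde z)$ replaces $A$ by $(A\circ\phi+d\phi)/\phi'$. This preserves \eqref{eq:MC}, transforms the $\xi_i$ as vector fields, and multiplies $\omega_0$ by an element of $k^*$. In the new coordinate $\partial_b\g\subset\g$, so \eqref{eq:normal} gives $[\g,\zeta_b]\subset\g$. Bracketing with $1$, and also with $z$ if $r=3$, shows that $\zeta_b$ has degree at most two. Hence so does $A$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show, by induction on $\dim X$, that $\cF$ is algebraic or virtually additive. On a curve it is algebraic. By Lemma \ref{lem:domination} we may replace $X$ by a cover, and so take $e:U\to X$ and $f:U\to T$ as in Lemma \ref{lem:minimal}. If $e^*\cF$ is tangent to the fibres of $f$, then $\cF$ comes from a variety of smaller dimension by Lemma \ref{lem:descend}, and induction applies. Assume that it is not tangent to them.

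\begin{claim}
On some domination of $X$ there is a meromorphic vector field which is not tangent to the pull-back of $\cF$.
\end{claim}

\begin{proof}[Proof of the claim]
A very general fibre $U_t$ is simple and carries an induced foliation of codimension one. It is a curve, or it is covered by a torus by Theorem \ref{thm:simple}. In both cases a cover of $U_t$ has a meromorphic vector field not tangent to the foliation.

Let $P\to U$ be the projective completion of the vector bundle $T_U$. The image of our vector field is an irreducible subvariety $Z_t\subset P_t$ which is a cover of $U_t$. Its general point is a vector tangent to $U_t$ and not tangent to $e^*\cF$. Lemma \ref{lem:spread} gives a family $Z\to\widetilde T$ whose general member has the same properties. Thus $Z$ is a cover of the main component of $U\times_T\widetilde T$, and it dominates $X$. The sheaf $T_{Z/\widetilde T}$ is generically isomorphic to the pull-back of $T_{U/T}$. The tautological meromorphic section of the latter is the required vector field.
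\end{proof}

Replace $X$ by this domination. By Lemma \ref{lem:GV}, we may assume that $\cF$ is defined by $\omega_0$, where $A=\omega_0+z\omega_1+z^2\omega_2$ satisfies \eqref{eq:MC}. Let $E$ be the trivial bundle of polynomials in $z$ of degree at most two, with the bracket of vector fields and the connection
\[
\nabla p=dp-Ap'+A'p.
\]
By \eqref{eq:MC} it is a flat meromorphic $\sltwo$-bundle. After another domination, one of the alternatives of Lemma \ref{lem:flat} holds.

\medskip
\noindent\textbf{Case 1: there is a horizontal meromorphic section $p=p_0+p_1z+p_2z^2\neq0$.}
If the lowest term of $p$ were $p_jz^j$ with $j\geq1$, the coefficient of $z^{j-1}$ in $\nabla p$ would be $-jp_j\omega_0\neq0$. So $p_0\neq0$. The constant terms of $\nabla p=0$ and of \eqref{eq:MC} are
\[
dp_0=p_1\omega_0-p_0\omega_1,\qquad d\omega_0=\omega_0\wedge\omega_1.
\]
They give $d(\omega_0/p_0)=0$.

\medskip
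\noindent\textbf{Case 2: $E$ is the pull-back of a flat meromorphic bundle $K$ on a Moishezon variety.}
The line spanned by $z^2$ defines a meromorphic map from $X$ to the bundle of lines in $K$, which is Moishezon. Along a general fibre of this map the line is horizontal. Since
\[
\nabla(z^2)=-2z\,\omega_0-z^2\omega_1,
\]
the form $\omega_0$ vanishes on that fibre. Hence $\cF$ is algebraic.

\medskip
Lemma \ref{lem:domination} now gives the alternative on the original manifold.

Finally, suppose that $\cF$ is not algebraic. Choose a Galois cover with group $\Gamma$ and a closed form $\omega$ on it which defines the foliation. For $g\in\Gamma$ we have $g^*\omega=u_g\omega$ with $u_g$ meromorphic and $du_g\wedge\omega=0$. A nonconstant $u_g$ would make the foliation algebraic. So $g\mapsto u_g$ is a character, and $\omega$ descends to the quotient by its kernel. That quotient is a cyclic cover of $X$.
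\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:proj}]
By Theorem \ref{thm:main}, $\cF$ comes from the algebraic reduction. This is not a curve, since a foliation with a meromorphic first integral is defined by an exact form. Its fibres are tangent to $\cF$, so under the last hypothesis they are points. Then $X$ is Moishezon and K\"ahler, hence projective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BLN}]
Both alternatives of the conjecture are stable under dominant pull-back, which settles the algebraic case. Otherwise Theorem \ref{thm:main} gives a closed form defined up to roots of unity. So $\cF$ is transversely affine, and in particular transversely projective.
\end{proof}

\section{Examples}
We show that non-algebraic foliations occur over every algebraic reduction, and that the cover in Theorem \ref{thm:main} can have any degree. Fix a torus $T_0$ of dimension two with $a(T_0)=0$, and a holomorphic $1$-form $\alpha\neq0$ on it.

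\begin{example}
Let $B$ be a projective manifold and $\eta$ a closed rational $1$-form on $B$. The algebraic reduction of $B\times T_0$ is $B$. The form $\eta+\alpha$ does not vanish on its fibres, so the foliation it defines is not algebraic.
\end{example}

\begin{example}
Let $m\geq2$ and let $\zeta$ be a primitive $m$-th root of unity. On $T=T_0^m$ consider
\[
\omega=\sum_{j=1}^m\zeta^j\operatorname{pr}_j^*\alpha.
\]
The cyclic permutation of the factors multiplies $\omega$ by a primitive $m$-th root of unity. So the foliation $\omega=0$ descends to a foliation $\cF$ on a K\"ahler resolution $X$ of $T/(\mathbb Z/m)$. It is not algebraic, because $a(X)=0$.

Suppose that a meromorphic form $\omega'$ defines $\cF$ on a cover $X'$. On a dominating component of $X'\times_XT$, the ratio $\omega'/\omega$ is a meromorphic function, hence a constant. The $m$ sheets of $T$ over $X$ carry $m$ distinct determinations of $\omega$, so $\omega'$ singles out one sheet at each general point of $X'$. Thus $X'\dashrightarrow X$ factors through $T$, and its degree is divisible by $m$.
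\end{example}

\end{document}
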